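\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Capa}{cap}
\DeclareMathOperator{\tr}{tr}

\title{Spanning tree universality throughout the supercritical phase\\ of the arboreal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{arboreal gas} is the random spanning forest that gives weight $\beta$ to each edge. We study it on $\Z^d$, $d\ge3$, assuming only that infinite trees exist. We prove that the path from a vertex to infinity has the same scaling limit as in the uniform spanning tree: Kozma's limit of loop-erased random walk for $d=3$, and Brownian motion for $d\geq4$. We also prove that $0$ and $x$ lie in a common finite tree with probability asymptotic to a constant times $|x|^{2-d}$, and that for $d\ge5$ they lie in a common tree with probability of order $|x|^{4-d}$. The main step represents the infinite trees by a spanning forest in a mixing random environment whose conductances have all positive and negative moments. These moment bounds come from log-concavity, and require neither large $\beta$ nor monotonicity in $\beta$.
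\end{abstract}

\tableofcontents

\section{Introduction}

Given $\beta>0$, the \textbf{$\beta$-arboreal gas} on a finite graph is the random spanning forest $A$ with $\pr(A=F)\propto\beta^{|F|}$, where $|F|$ counts edges. It is Bernoulli percolation conditioned to have no cycle, and on a connected graph it tends to the uniform spanning tree as $\beta\to\infty$. A basic prediction is that this limit governs the entire percolating phase: once infinite trees exist, they should look like those of the uniform spanning forest on large scales.

Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} showed that there are no infinite trees on $\Z^2$. For $d\geq3$ and \emph{sufficiently large} $\beta$, Bauerschmidt, Crawford and Helmuth \cite{BCH} used the renormalization group to construct infinite trees and to show that finite connections decay like $|x|^{2-d}$. Halberstam and Hutchcroft \cite{HH} developed the theory of Gibbs measures for the model. They proved that, under a translation-invariant Gibbs measure, every infinite tree is one-ended, and that there is at most one when $d\le4$. They also showed that the infinite trees form a uniform spanning forest of the subgraph that their vertices induce. As they explain, going further requires quantitative control of the random walk on this subgraph, which is hard to obtain even for large $\beta$.

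In this paper we identify the scaling limit of the infinite branches, and the decay of connection probabilities, at every supercritical $\beta$. Throughout, $d\geq3$, $\beta\in(0,\infty)$, and $\pr$ is a translation-invariant $\beta$-arboreal gas Gibbs measure on $\Z^d$ in the sense of \cite{HH}. We call $\pr$ \textbf{supercritical} if
\[
\theta:=\pr(0\con\infty)>0 .
\]
On the event $\{0\con\infty\}$, let $\Gamma$ be the unique infinite simple path in $A$ starting at $0$. We view it as a curve in the sphere $\R^d\cup\{\infty\}$, and use the uniform topology on curves modulo reparametrization.

\begin{theorem}\label{thm:scaling}
Let $\pr$ be supercritical. Under $\pr(\,\cdot\mid0\con\infty)$, the curve $n^{-1}\Gamma$ converges in law as $n\to\infty$ to the scaling limit of loop-erased simple random walk on $\Z^d$. For $d\geq4$ this is a Brownian path, and for $d=3$ it is the whole-space version of Kozma's limit \cite{K}.
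\end{theorem}

\begin{theorem}\label{thm:twopoint}
Let $\pr$ be supercritical.
\begin{enumerate}
\item There is a constant $b\in(0,\infty)$ such that $\pr(0\con x,\ 0\not\con\infty)\sim b|x|^{2-d}$ as $|x|\to\infty$.
\item If $d\geq5$, then $\pr(0\con x)\asymp|x|^{4-d}$ as $|x|\to\infty$.
\end{enumerate}
\end{theorem}

The first part extends the Goldstone asymptotics of \cite{BCH} from large $\beta$ to the whole supercritical phase. The second gives the connectivity exponent of the uniform spanning forest. It implies in particular that the number of infinite trees cannot be finite and nonzero when $d\geq5$, as conjectured in \cite{BCH,HH}.

\medskip
\noindent\textbf{About the proof.} We replace the induced subgraph of \cite{HH} by an environment with no holes. Orient each infinite tree of $A$ towards its end. For a finite tree $S\subseteq\Z^d$ and a vertex $z\in S$, write $\{S\to z\}$ for the event that $S$ lies in an infinite tree and all its edges point towards $z$. Given transient conductances $c$ on $\Z^d$, write $\bP^c$ for the law of the associated wired uniform spanning forest, oriented by Wilson's algorithm rooted at infinity \cite{BLPS}. Our main technical result is the following.

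\begin{theorem}\label{thm:env}
Let $\pr$ be supercritical. There is a positive random field $(\psi_x)_{x\in\Z^d}$, mixing and invariant under all automorphisms of $\Z^d$, with the following properties.
\begin{enumerate}
\item $\E\psi_0=\theta$, and $\E\psi_0^p<\infty$ for every $p\in\R$.
\item The conductances $c_{xy}=\beta\psi_x\psi_y$ are transient, and their Green function $g$ satisfies
\begin{equation}\label{eq:finite}
\pr(x\con y,\ x\not\con\infty)=\E[\psi_x\psi_y\,g(x,y)].
\end{equation}
\item For every finite tree $S$ and $z\in S$,
\begin{equation}\label{eq:subtree}
\pr(S\to z)=\E\Big[\psi_z^{-1}\prod_{y\in S}\psi_y^{2-\deg_S(y)}\ \bP^c(S\to z)\Big].
\end{equation}
\end{enumerate}
\end{theorem}

Here $g$ is the inverse of the weighted Laplacian, so that $g(x,y)c(y)$ is the expected number of visits to $y$ from $x$, where $c(y)=\sum_zc_{yz}$. Taking $S$ to be a path from $0$ to $z$ shows that $\Gamma$ is exactly a loop-erased random walk in the environment $c$, biased by $\psi_0/\theta$.

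\medskip
\noindent\textbf{Moment bounds from log-concavity.} In finite volume, $\log\psi$ is the horospherical field of the $\mathbb H^{2|4}$ model, which was introduced into the subject in \cite{BCHS}. We use the random Schr\"odinger coordinates of Sabot, Tarr\`es and Zeng \cite{STZ}. In these coordinates the measure is log-concave and each $\psi_x$ is log-convex. Hence the logarithm of a block average of $\psi$ has a log-concave distribution function. A law of large numbers, with no rate, then forces negative moments of every order. Convexity has been used to bound lower tails in Gaussian settings before; see for instance \cite{PV}. Our other finite-volume input is a stable polynomial found by Purbhoo \cite{P}. A one-variable version of it was used by Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} to prove locality of the free energy.

\medskip
\noindent\textbf{Loop-erased walk in the environment.} The moment bounds make the homogenization theory of Andres, Deuschel and Slowik \cite{ADS} available. For $d=3$ we also use the characterization of Kozma's limit that was conjectured by Sapozhnikov and Shiraishi \cite{SS} and proved by Cai, Li and Shiraishi \cite{CLS}. Our verification of its hypothesis follows the outline of \cite{SS}. The same characterization gives universality on a class of reversible networks in \cite{CC}, and we make no claim to that strategy.

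\begin{remark}
We do not prove that the set of supercritical $\beta$ is an interval, and we neither prove nor use the negative correlation conjecture for forests. Theorem~\ref{thm:scaling} concerns one branch; we do not treat the joint limit of all branches.
\end{remark}

Constants $C$ and $c_i$ are positive and may depend on $d$, $\beta$ and $\theta$. We write $\langle x\rangle=1+|x|$.

\section{Gibbs measures and wired boxes}\label{sec:gibbs}

In this section we show that $\pr$ can be approximated by wired boxes, in a way that respects connections to infinity.

\subsection{Definitions}

A \textbf{finite network} consists of a finite set $V$, symmetric edge weights $W_{xy}\geq0$ with $W_{xx}=0$, and a field $h\in[0,\infty)^V$. We regard $h_x$ as the weight of an edge from $x$ to an extra vertex $\partial$. The arboreal gas $A$ on $V\cup\{\partial\}$ weights each forest by the product of its edge weights, and has partition function $Z$. Trees that do not contain $\partial$ are called \textbf{unrooted}. Let
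\[
m_x=\pr(x\con\partial),\qquad \tau_{xy}=\pr(x\con y,\ x\not\con\partial).
\]
Attaching an unrooted tree to $\partial$ shows that $m=\tau h$. For a real symmetric matrix $M$ on $V$, let $M[A]$ be the matrix indexed by the unrooted trees with entries $\sum_{x\in T,\,y\in T'}M_{xy}$, and set
\[
R(M)=\E\det(I+M[A]).
\]
The linear term of $R$ is $\sum\tau_{xy}M_{xy}$. If $M$ is diagonal, $ZR(M)$ is the partition function with $M$ added to the field. We have $R(M)>0$ if $M\succeq0$, and also if $M$ is supported on a set $B$ and $\|M\|<1/|B|$.

Let $L$ be the Laplacian of $W$ and let $\partial_x=\partial/\partial M_{xx}$. Purbhoo \cite[Theorems 3.2 and 4.2, Lemma 5.1]{P} proves that
\begin{equation}\label{eq:purbhoo}
ZR(M)=\prod_{\{x,y\}}(1-W_{xy}\partial_x\partial_y)\,\det(I+L+\diag h+M),
\end{equation}
and that this is a multiaffine real stable polynomial in $(h,z)$ when $M=\sum_iz_iv_iv_i^{T}$. Such polynomials satisfy the Rayleigh inequalities at every real point \cite{Br}. Writing $D_v$ for the derivative in the direction $vv^T$, we therefore have
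\begin{equation}\label{eq:mono}
D_v^2R=0,\qquad\text{and}\qquad \frac{\partial}{\partial h_x}D_v\log R(M)\leq0\quad\text{wherever }R(M)>0 .
\end{equation}
Letting $h_x\to\infty$ glues $x$ to $\partial$. Thus gluing vertices to $\partial$ decreases $R(M)$ for $M\succeq0$, and decreases $\tau$ as a quadratic form.

\subsection{Approximation by wired boxes}

The \textbf{wired box} $\Lambda$ is the network with weights $\beta$ obtained by gluing the boundary vertices of $\Lambda$ to $\partial$. We mark its quantities with a superscript $\Lambda$, setting $m^\Lambda=1$ and $\tau^\Lambda=0$ off the interior. Let $\tau(x,y)=\pr(x\con y,\ x\not\con\infty)$.

\begin{proposition}\label{prop:wired}
As $\Lambda\uparrow\Z^d$, the arboreal gas on the wired box converges weakly to $\pr$, and $m^\Lambda_x\to\theta$ and $\tau^\Lambda_{xy}\to\tau(x,y)$. Moreover $m_x^\Lambda\geq\theta$ and $\tau^\Lambda\preceq\tau$ for every $\Lambda$.
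\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:wired}]
Fix a finite set $B$ and consider matrices supported on $B$. On these, the polynomials $R$ of all networks form a bounded set in a finite-dimensional space. By \eqref{eq:mono}, $R^\Lambda(M)$ increases with $\Lambda$ for $M\succeq0$, so $R^\Lambda$ converges to a polynomial $R^{\rm w}$. Likewise $\tau^\Lambda$ increases as a form, and $m^\Lambda_x$ decreases to a limit $\theta^{\rm w}$ that does not depend on $x$.

By \cite[Sections 2.2 and 3.2]{HH}, the law of $A$ in $\Lambda$ given the edges outside is the arboreal gas on a quotient $\Lambda/\phi$. Here $\phi$ identifies boundary vertices that are connected outside $\Lambda$, and glues to $\partial$ those connected to infinity outside $\Lambda$. The unrooted trees of this network correspond to the finite trees of $A$ that meet $\Lambda$. Further gluing turns $\Lambda/\phi$ into the wired box, so $m_x^\phi\leq m_x^\Lambda$ and $\theta\leq\theta^{\rm w}$.

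For the reverse inequality, add a field $s\in(0,1)$ at every vertex of $\Lambda$. Deleting an edge of weight $w$ changes a partition function by a factor of at most $1+w$. Together with \eqref{eq:mono}, this gives
\[
\log\E\Big[\prod_{T\text{ finite}}(1+s|T\cap\Lambda|)\Bigm|\phi\Big]\leq\log R^\Lambda(sI)+O(|\partial\Lambda|)\leq s(1-\theta^{\rm w})|\Lambda|+O(|\partial\Lambda|).
\]
Let $T_0$ be the tree of the origin. By Jensen's inequality, and since $k^{-1}\log(1+sk)$ decreases in $k$, the left side has mean at least $|\Lambda|\,\E[|T_0|^{-1}\log(1+s|T_0|);|T_0|<\infty]$. Dividing by $s|\Lambda|$, letting $\Lambda\uparrow\Z^d$ and then $s\downarrow0$, we get $\theta=\theta^{\rm w}$. Hence $\tau_{xx}^\phi-\tau_{xx}^\Lambda\to0$ in $L^1$.

We claim that $R^\phi\to R^{\rm w}$ in probability. By compactness, it suffices to show that a limit point $R$ whose linear term has the same diagonal as that of $R^{\rm w}$ equals $R^{\rm w}$. By \eqref{eq:mono}, $D_v\log(R/R^{\rm w})\geq0$ in a neighbourhood of $0$. Suppose that $R\ne R^{\rm w}$, and let $q$ be the lowest nonzero homogeneous part of $R-R^{\rm w}$. It is also the lowest part of $\log(R/R^{\rm w})$, so $D_vq\geq0$ everywhere. But $D_vq$ is affine along every line with a rank-one direction, so it is constant along those lines, and hence constant. Thus $q$ is linear, and its gradient is positive semidefinite with zero diagonal. This gives $q=0$, a contradiction.

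Taking linear terms shows that $\tau(x,y)=\E\tau^\phi_{xy}=\lim\tau^\Lambda_{xy}$. Finally, by \eqref{eq:purbhoo}, changing the weights inside $B$ by amounts $\delta_{xy}$ multiplies $Z$ by the value of $\prod(1-\delta_{xy}\partial_x\partial_y)R$ at the Laplacian of $\delta$. So $R$ determines the generating function of the edges of $A$ in $B$, linearly, and weak convergence follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:env}}\label{sec:env}

In this section we construct $\psi$ on finite networks, bound its moments uniformly over wired boxes, and pass to the limit.

\subsection{A log-concave representation}

Consider a finite network in which every vertex is joined to $\partial$ by a path of positive weight. For $\xi\in\R^V$ let $H=\diag\xi-W$. On the convex set $\{H\succ0\}$ define
\[
G=H^{-1},\qquad\psi=Gh,\qquad\psi_\partial=1 .
\]
We use the following integral \cite{STZ,LW,SZ}, valid for $s\in(0,\infty)^V$:
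\begin{equation}\label{eq:stz}
\int_{H\succ0}e^{-\frac12\sum_xs_x^2\xi_x-\frac12h\cdot Gh}\frac{d\xi}{\sqrt{\det H}}
=\frac{(2\pi)^{|V|/2}}{\prod_xs_x}\exp\Big(-\sum_{\{x,y\}}W_{xy}s_xs_y-\sum_xh_xs_x\Big).
\end{equation}
Let $\nu$ be the normalized integrand at $s=1$. Differentiating \eqref{eq:stz} at most once in each $s_x^2$ shows that the $\nu$-mean of a multiaffine polynomial $f(\xi)$ is the value of $\prod(1-W_{xy}\partial_{\xi_x}\partial_{\xi_y})f$ at $\xi_x=1+h_x+\sum_yW_{xy}$. By \eqref{eq:purbhoo}, the $\nu$-mean of $\det(H+M)$ is therefore $ZR(M)$. From now on $\xi$ has the law
\[
d\mu=Z^{-1}\det H\,d\nu\ \propto\ \sqrt{\det H}\;e^{-\frac12\sum_x\xi_x-\frac12h\cdot Gh}\,d\xi .
\]
Then $\E\det(I+GM)=R(M)$. In particular $\E G=\tau$ and $\E\psi=m$.

Give each edge $xy$, including the edges at $\partial$, the conductance $c_{xy}$ equal to $\psi_x\psi_y$ times its weight. Since $H\psi=h$, the Laplacian of $c$ with Dirichlet condition at $\partial$ is $(\psi_xH_{xy}\psi_y)$. Its inverse is $g(x,y)=G_{xy}/\psi_x\psi_y$.

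\begin{lemma}\label{lem:rep}
The following hold.
\begin{enumerate}
\item[(a)] For a tree $S$ containing $\partial$, with other vertices $U$, and the spanning tree $\mathcal T$ weighted by $c$,
\[
\pr(S\subseteq A)=\E\Big[\prod_{y\in U}\psi_y^{2-\deg_S(y)}\,\bP^c(S\subseteq\mathcal T)\Big].
\]
\item[(b)] The measure $\mu$ is log-concave, and each $\psi_x$ is a log-convex function of $\xi$.
\item[(c)] $\Var F(\psi)\leq\E[\nabla F\cdot G\nabla F]$ for every integrable $C^1$ function $F$.
\item[(d)] $\E\psi_x^{3+p}=\E\psi_x^{-p}$ for every $p\in\R$.
\item[(e)] For $s\in(0,\infty)^V$,
\[
\E\, e^{-\frac12\sum_x(s_x^2-1)\xi_x}=e^{-\sum W_{xy}(s_xs_y-1)-\sum h_x(s_x-1)}\;\E\prod_{x\in V}s_x^{\deg_A(x)-3}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rep}]
(a) The coefficient of $\prod_{x\in U}M_{xx}$ in $ZR(M)$ is the partition function with $U$ glued to $\partial$. So $\pr(S\subseteq A)$ is the weight of $S$ times $\E\det G|_U$. By the matrix-tree theorem, $\bP^c(S\subseteq\mathcal T)=\prod_{e\in S}c_e\cdot\det g|_U$. Compare the two formulas.

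(b) On positive definite matrices, $\log\det H$ is concave and $h\cdot H^{-1}h$ is convex. The Neumann series for $G$ writes $\psi_x$ as a sum of nonnegative multiples of monomials in the variables $\xi_y^{-1}$. Sums of log-convex functions are log-convex.

(c) The Hessian of minus the log-density is $\frac12G_{xy}^2+\psi_xG_{xy}\psi_y$, which dominates the matrix $(\psi_xG_{xy}\psi_y)$. Also $\partial F(\psi)/\partial\xi_x=-\psi_x(G\nabla F)_x$. Apply the Brascamp--Lieb variance inequality \cite{BL}.

(d) Condition on $(\xi_y)_{y\neq x}$ and let $t=1/G_{xx}$, which is a translate of $\xi_x$. By the Schur complement formula there is $w>0$, depending only on the conditioning, such that $\psi_x=w/t$, $\det H\propto t$, and $h\cdot Gh=\text{const}+w^2/t$. So $\psi_x$ has conditional law proportional to $u^{-3/2}e^{-w(u+1/u)/2}\,du/u$. Substitute $1/u$ for $u$.

(e) By \eqref{eq:stz}, the normalizing integral of $\mu$ is $(2\pi)^{|V|/2}Ze^{-\sum W_{xy}-\sum h_x}$. The substitution $\xi_x\mapsto s_x^{-2}\xi_x$ turns the tilted integral into $\prod s_x^{-3}$ times the normalizing integral for the weights $W_{xy}s_xs_y$ and $h_xs_x$.
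\end{proof}

\subsection{Moment bounds}

The next proposition is the only place where supercriticality is used directly. Let $\psi^\Lambda$ be the field of the wired box, extended by $1$ off the interior $V$.

\begin{proposition}\label{prop:moments}
If $\theta>0$, then $\sup_{\Lambda,x}\E(\psi_x^\Lambda)^p<\infty$ for every $p\in\R$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
By Lemma~\ref{lem:rep}(d) it suffices to bound negative moments. Fix $p>0$ and $x\in V$. Let $B$ be the cube of radius $\ell$ about $x$, and let $Y$ be the average of $\psi^\Lambda$ over $B$. By Proposition~\ref{prop:wired} and Lemma~\ref{lem:rep}(c),
\begin{equation}\label{eq:lln}
\theta\leq\E Y\leq1,\qquad\Var Y\leq\eps_\ell:=|B|^{-2}\sum_{y,z\in B}\tau(y,z).
\end{equation}
We have $\eps_\ell\to0$, since $\tau(0,y)\leq\pr(|y|\leq|T_0|<\infty)\to0$. The inequalities of Markov and Chebyshev give
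\[
\mu(Y\leq2)\geq\tfrac12,\qquad\mu(Y\leq\theta/2)\leq4\eps_\ell/\theta^2 .
\]
By Lemma~\ref{lem:rep}(b), the set $\{(\xi,t):\log Y\leq t\}$ is convex and $\mu$ is log-concave. Pr\'ekopa's theorem \cite{Pr} therefore shows that $t\mapsto\mu(\log Y\leq t)$ is log-concave. Extrapolating from the two values above,
\[
\mu\big(Y\leq2(\theta/4)^k\big)\leq(8\eps_\ell/\theta^2)^k\qquad\text{for all }k\geq1 .
\]
Choose $\ell$ so that $8\eps_\ell\theta^{-2}(4/\theta)^{2p}\leq\frac12$. Then $\E Y^{-2p}$ is bounded uniformly in $\Lambda$ and $x$.

It remains to compare $\psi_x$ with $Y$. The equation $H\psi=h$ reads $\xi_z=\beta\sum_{y\sim z}\psi_y/\psi_z$ for $z\in V$. Following a simple path from $x$ to any vertex of $B$, stopped if it leaves $V$, gives
\[
Y\leq\psi_x\prod_{z\in B\cap V}(1+\xi_z/\beta).
\]
Lemma~\ref{lem:rep}(e), with $s_z=2^{-1/2}$ and $s=1$ elsewhere, gives $\E e^{\xi_z/4}\leq2^{3/2}e^{2d\beta}$. Since $\ell$ is fixed, H\"older's inequality completes the proof.
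\end{proof}

\subsection{The infinite-volume limit}

We need two deterministic estimates from \cite[Sections 1.2 and 3]{ADS}. For a ball $B$, let $\Theta(B)$ be one plus the product of the averaged $\ell^{2d}(B)$ norms of $c(x)$ and $\sum_{y\sim x}c_{xy}^{-1}$. There are constants $C,\alpha$ depending only on $d$ such that every positive $c$-harmonic function $u$ on $B$ satisfies
\begin{equation}\label{eq:harnack}
\max_{\frac12B}u\leq C\,\Theta(B)^\alpha\,\frac1{|B|}\sum_Bu,\qquad\qquad\max_{\frac12B}u\leq Ce^{C\Theta(B)^\alpha}\min_{\frac12B}u .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:env}]
Let $v$ be the uniform probability measure on a cube of radius $r\geq0$, and let $j$ be the current from $v$ to infinity for unit conductances. Thomson's principle gives $v\cdot g^\Lambda v\leq\sum_ej_e^2/c_e$. By Proposition~\ref{prop:moments},
\begin{equation}\label{eq:thomson}
\|v\cdot g^\Lambda v\|_{L^p}\leq C_p(1+r)^{2-d}\qquad\text{for every }p<\infty .
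\end{equation}
So $(\psi^\Lambda,g^\Lambda)$ has subsequential limits $(\psi,g')$ in law as $\Lambda\uparrow\Z^d$, and all moments converge. By Fatou's lemma, $\Theta$ is almost surely bounded along some sequence of balls about $0$ with radii tending to infinity. By \eqref{eq:harnack}, every nonnegative $c$-harmonic function on $\Z^d$ is then constant.

\emph{The Green function.} The function $g'(\cdot,y)$ is nonnegative and solves the equation defining $g(\cdot,y)$. So $c$ is transient, and $g'-g$ is nonnegative and harmonic in each variable. It is therefore constant, and the constant vanishes by \eqref{eq:thomson}. This proves \eqref{eq:finite}. Now apply the first inequality of \eqref{eq:harnack} in each variable, on balls of radius $|x-y|/4$, and use \eqref{eq:thomson} for a cube containing both balls. We obtain
\begin{equation}\label{eq:green}
\|g(x,y)\|_{L^p}\leq C_p\langle x-y\rangle^{2-d}\qquad\text{for every }p<\infty .
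\end{equation}

\emph{Invariance.} By Lemma~\ref{lem:rep}(e) and Proposition~\ref{prop:wired}, the field $\xi_x=\beta\sum_{y\sim x}\psi_y/\psi_x$ has the same law for all limits, along all exhaustions by boxes. So any two limits $\psi,\psi'$ can be coupled to have the same $\xi$. Then $\psi'/\psi$ is $c$-harmonic, hence constant. By \eqref{eq:lln}, the block averages of both fields converge in probability to $\theta$, so the constant is $1$. The limit law is therefore unique, and so it is invariant under automorphisms.

\emph{Mixing.} Let $F$ be a bounded local function of $\log\psi$ with bounded continuous gradient, and let $F_x$ be its translate by $x$. Lemma~\ref{lem:rep}(c) and \eqref{eq:green} give
\[
\Var\Big(\frac1k\sum_{i=1}^kF_{x_i}\Big)\leq\frac{C_F}{k^2}\sum_{i,j}\langle x_i-x_j\rangle^{2-d}.
\]
Any sequence tending to infinity contains $k$ points for which the right side is at most $2C_F/k$. By Cauchy--Schwarz, $F_x-\E F$ tends weakly to $0$ in $L^2$ as $x\to\infty$. This is mixing.

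\emph{The formula \eqref{eq:subtree}.} In a wired box, interpret $\{S\to z\}$ as the event that $S\subseteq A$ and $z\con\partial$ without using the edges of $S$. Summing Lemma~\ref{lem:rep}(a) over the path from $z$ to $\partial$ gives \eqref{eq:subtree} for the box. If $U$ is the vertex set of $S$, the matrix-tree theorem gives
\[
\bP^c(S\to z)=\prod_{e\in S}c_e\cdot\det g|_U\cdot\big((g|_U)^{-1}\mathbf 1\big)_z ,
\]
the last factor being the equilibrium measure of $U$ at $z$. By exhaustion, the same polynomial formula holds for the oriented wired forest on $\Z^d$. So the right side of \eqref{eq:subtree} converges.

On the left, replace ``$z\con\partial$'' by the local condition that $z$ is connected to distance $r$ without using $S$. Deleting the edges of $S$ shows that the error is at most $\beta^{|S|}$ times the probability that $z$ is connected to distance $r$ but not to $\partial$. By Proposition~\ref{prop:wired}, this tends to $0$ as $\Lambda\uparrow\Z^d$ and then $r\to\infty$. Since the infinite trees are one-ended, the left side converges to $\pr(S\to z)$.
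\end{proof}

\section{Proof of Theorem~\ref{thm:twopoint}}\label{sec:twopoint}

In this section we combine Theorem~\ref{thm:env} with homogenization. We write $\bP_x$ for the law of the discrete-time random walk $X$ with conductances $c$, started at $x$.

By the ergodic theorem, $\Theta(B(ny,nr))$ converges almost surely to a constant for all $y\in\R^d$ and $r>0$. Iterating \eqref{eq:harnack} gives the following, almost surely and locally uniformly in $y$.
\begin{itemize}
\item[(H)] For large $n$, positive harmonic functions on $B(ny,nr)$ satisfy the Harnack inequality with a deterministic constant. They vary by a factor $1+o(1)$ on concentric balls of radius $o(n)$.
\end{itemize}
The quenched invariance principle and the local limit theorem for the Green kernel \cite[Section 1.4]{ADS} hold for ergodic conductances with $\E c_e^p,\E c_e^{-q}<\infty$ and $1/p+1/q<2/d$. In our setting they give the following.

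\begin{theorem}[Andres, Deuschel and Slowik]\label{thm:ads}
Almost surely, the diffusively rescaled walk from $0$ converges in law to a nondegenerate isotropic Brownian motion, and $|x|^{d-2}g(0,x)\to a$ as $|x|\to\infty$ for a constant $a>0$.
\end{theorem}

Isotropy comes from the lattice symmetries. The second limit is stated in \cite{ADS} for each fixed direction, and (H) makes it uniform. By \eqref{eq:green} it also holds in every $L^p$.

We also use a lemma of Lyons, Peres and Schramm \cite{LPS}. If $X$ and $Y$ are independent transient or killed Markov chains with the same transition kernel, and $\pi$ is any fixed path ending at $X_0$, then
\begin{equation}\label{eq:lps}
\bP(\text{the loop erasure of $\pi$ followed by $X$ meets }Y)\geq2^{-8}\,\bP(X\text{ meets }Y).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:twopoint}]
By \eqref{eq:finite}, Theorem~\ref{thm:ads} and mixing,
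\[
|x|^{d-2}\tau(0,x)=a\,\E[\psi_0\psi_x]+o(1)\longrightarrow a\theta^2 .
\]
This proves the first part.

Now let $d\geq5$. Let $X$ and $Y$ be conditionally independent walks from $0$ and $x$. Let $\mathcal M$ be the event that $Y$ hits the loop erasure of $X$, let $\zeta$ be the first point that it hits, and put $w=\psi_0\psi_x/\psi_\zeta$. Sum \eqref{eq:subtree} over paths $S$ from $0$ to $x$ and over $z\in S$. By Wilson's algorithm,
\[
\pr(0\con x,\ 0\con\infty)=\E[w;\mathcal M].
\]
Let $p(y,z)=\bP_y(\text{hit }z)=g(y,z)/g(z,z)\leq c(z)g(y,z)$. Given the environment, $\zeta=z$ has probability at most $p(0,z)p(x,z)$. So H\"older's inequality and \eqref{eq:green} give
\begin{equation}\label{eq:upper}
\E[w+w^{-1};\mathcal M]\leq C\sum_z\langle z\rangle^{2-d}\langle z-x\rangle^{2-d}\leq C|x|^{4-d}.
\end{equation}
With the first part, this proves the upper bound.

For the lower bound, let $N$ be the number of vertices visited by both walks. Summing $\E[p(0,z)p(x,z)]$ over $2|x|\leq|z|\leq3|x|$ and using Theorem~\ref{thm:ads} gives $\E N\geq c_1|x|^{4-d}$ for large $x$. Splitting according to the order in which each walk visits two vertices gives
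\[
\E N^2\leq C\sum_{y,z}\langle z\rangle^{2-d}\big(\langle z-x\rangle^{2-d}+\langle y-x\rangle^{2-d}\big)\langle y-z\rangle^{4-2d}\leq C|x|^{4-d},
\]
since $2d-4>d$. Hence $\pr(N>0)\geq c_2|x|^{4-d}$, and \eqref{eq:lps} gives the same order for $\pr(\mathcal M)$. Finally,
$\E[w;\mathcal M]\geq\pr(\mathcal M)^2/\E[w^{-1};\mathcal M]$, and we conclude by \eqref{eq:upper}.
\end{proof}

\section{Loop-erased random walk in the environment}\label{sec:lerw}

In this section we prove Theorem~\ref{thm:scaling}. Most of the work is in three dimensions, where we need the following proposition. Start $X$ at $0$, let $\eta_t$ be the loop erasure of $X[0,t]$, let $T$ be the exit time of $D=B(0,n)$, and put $K_n=\eta_T$.

\begin{proposition}\label{prop:ball}
Let $d=3$. The quenched law of the curve $n^{-1}K_n$ converges in probability to the same limit as for unit conductances.
\end{proposition}

We deduce it from the following theorem \cite[Theorem 1.1]{CLS}.

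\begin{theorem}[Cai, Li and Shiraishi]\label{thm:cls}
Let $K$ be a random simple curve from $0$ to the boundary of the unit ball of $\R^3$, meeting the boundary only at its end. Add to $K$ all the loops that meet it in an independent Brownian loop soup of intensity one in the ball, and take the closure. If the result has the law of the range of Brownian motion stopped on the boundary, then $K$ has the law of the scaling limit of loop-erased random walk.
\end{theorem}

\subsection{Preliminaries}

Let $d=3$, and call a length \textbf{macroscopic} if it is a fixed positive multiple of $n$. Every sequence of values of $n$ has a subsequence along which, almost surely, (H) and the following hold uniformly for points in $B(0,2n)$.
\begin{itemize}
\item[(I)] If $y_n/n\to y$, the rescaled walk from $y_n$ converges to Brownian motion from $y$, modulo reparametrization.
\item[(G)] $g(y,z)=(a+o(1))/|y-z|$ at macroscopic distances.
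\item[(S)] $\sum_{y,z\in B(v,s)}g(y,z)^2\leq Cs^4$ for each macroscopic $s$ and all large $n$.
\end{itemize}
Indeed, by Egorov's theorem, the limits in Theorem~\ref{thm:ads} are uniform on a set of environments of positive probability. By the ergodic theorem, every point of $B(0,2n)$ is within $o(n)$ of a site from which the environment belongs to this set. Now (H), applied to $g$ and to the exit distribution of a small macroscopic ball, gives (G) and (I). By \eqref{eq:green}, pairs at distance $o(n)$ contribute $o(n^4)$ in mean to the sum in (S), and (G) handles the other pairs.

We fix such a subsequence and environment. Optional stopping for $g(\cdot,v)$ shows that, at macroscopic scales,
\begin{equation}\label{eq:hit}
\bP_y(\text{hit }B(v,r))\leq(1+o(1))\,r/|y-v| .
\end{equation}
We write $e_E$ for the equilibrium measure of a finite set $E$ and $\Capa(E)$ for its total mass, so that $\bP_y(\text{hit }E)=\sum_zg(y,z)e_E(z)$.

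We use two standard facts about the loop measure $\lambda$ of the walk \cite[Chapter 9]{LL}. First, a walk with loop erasure $\eta$ consists of the steps of $\eta$ together with a closed walk $\ell_j$ at each vertex $\eta(j)$. Given $\eta$, the $\ell_j$ can be sampled from a Poisson soup of loops in $D$ with intensity $\lambda$: one concatenates the loops that contain $\eta(j)$ and no earlier vertex of $\eta$. Second, the loops meeting two disjoint sets $E$ and $E'$ have mass
\begin{equation}\label{eq:trace}
\lambda(E,E')=\sum_{j\geq1}\frac1j\tr Q^j ,
\end{equation}
where $Q(y,z)$, for $y,z\in E$, is the probability that the walk from $y$ hits $E'$ and next enters $E$ at $z$. Both facts also hold for killed walks.

\subsection{Hitting the loop erasure}

Call a path \textbf{$(\eps,\delta)$-hittable} if the following holds for each of its subarcs of diameter at least $\delta n$: a walk started within $\eps n$ of the subarc hits it before moving a distance $\delta n$, with probability at least $1-\delta$. For unit conductances, stronger forms of the next lemma are in \cite{K,SS}.

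\begin{lemma}\label{lem:hittable}
Fix $\delta>0$. As $n\to\infty$ and then $\eps\to0$, the probability that $K_n$ is $(\eps,\delta)$-hittable tends to $1$, and $n^{-2}\#\{t<T:\eta_t\text{ is not $(\eps,\delta)$-hittable}\}$ tends to $0$ in probability.
\end{lemma}

The idea is that every long arc carries a large erased loop, while an arc of small capacity usually carries none.

\begin{proof}[Proof of Lemma~\ref{lem:hittable}]
\emph{Step 1: large loops are erased often.} Fix a small macroscopic $s$. Split $X$ into \textbf{trials}, each running from its starting point $v$ until it leaves $B(v,2s)$. A trial \textbf{succeeds} if it contains a time $t'$ for which there is $t<t'$ such that $X[t,t']$ has diameter at least $\kappa s$, and $\eta_t=\eta_{t'}$ is an initial segment of every intermediate loop erasure. In that case $X[t,t']$ lies within a single $\ell_j$, whenever the walk is stopped after time $t'$. We claim that, for a small constant $\kappa$, each trial succeeds with conditional probability at least $c_3$ given the past.

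Run the trial until it leaves $B(v,s)$, and let $\eta$ be the loop erasure of the whole walk at that time. By (I) and (H), the sub-probability law of the point at which the trial next enters $B(v,s/4)$ dominates $c_4\rho$, where $\rho$ is a probability measure that does not depend on the exit point. So, with probability $c_4$, the rest of the trial contains an independent walk $Y$, started from $\rho$ and killed on leaving $B(v,s)$.

Count the intersections of $Y$ with the first part of the trial in the annulus $s/16\leq|z-v|\leq s/8$, giving each pair of visits to $z$ the weight $c(z)^{-2}$. By (G), both killed Green functions are of order $1/s$ in the annulus, so this count has mean of order $s$. By (G) and (S) its second moment is $O(s^2)$. Thus \eqref{eq:lps} shows that $Y$ hits $\eta$ with probability at least $c_5$. By \eqref{eq:hit}, for small $\kappa$, it hits $\eta$ at distance more than $\kappa s$ from the tip with probability at least $c_5/2$. On this event, let $\eta(i)$ be the earliest vertex of $\eta$ visited in the rest of the trial. That visit closes a walk containing the part of $\eta$ after $\eta(i)$, and the trial succeeds.

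\emph{Step 2: loops meeting a set of small capacity.} Let $u$ be macroscopic and $E\subseteq B(0,n+1)$. We claim that if $\Capa(E)<c_6u$, then with probability at least $1/2$ no loop of the soup with diameter at least $u$ meets $E$.

Partition $E$ into its intersections $E_i$ with a grid of cubes of side $u/100$, and put $J=\sum_i\Capa(E_i)/u$. By (G), the measure $\sum_ie_{E_i}$ has potential at most $27+CJ$ on $E$. Hence $\Capa(E)\geq Ju/(27+CJ)$, and $J$ is as small as we wish if $c_6$ is small.

Let $B_1$ and $B_2$ be the balls of radii $u/10$ and $u/3$ about the centre of the $i$th cube. Let $y$ be on the outer boundary of $B_2$, and let $z\in E_i$. Reversibility, (G) and \eqref{eq:hit} give
\[
\bP_y(\text{enter $E_i$ at }z)\leq\frac Cu\,c(z)\,\bP_z(\text{leave $B_1$ before returning to }E_i)\leq\frac{2C}u\,e_{E_i}(z).
\]
So the kernel in \eqref{eq:trace} for the pair $(E_i,B_2^c)$ satisfies $\tr Q^j\leq(2C\Capa(E_i)/u)^j$. A loop of diameter at least $u$ cannot stay in $B_2$. The loops in question therefore have total mass $O(J)$, which proves the claim.

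\emph{Step 3: all arcs have large capacity.} For a large constant $\Delta$, let
\[
r_k=2^{-k}n,\qquad s_k=r_k/(\Delta k),\qquad u_k=\kappa s_k/2 .
\]
Let $\mathcal F_k$ be the event that, before time $T$, some $\lfloor\Delta k/5\rfloor$ consecutive trials at scale $s_k$ all fail. For Brownian motion the number of trials has mean $O((n/s_k)^2)$. So the invariance principle and Step 1 give
\[
\limsup_n\bP_0(\mathcal F_k)\leq C(\Delta k2^k)^{-1}+(\Delta k2^k)^3(1-c_3)^{\lfloor\Delta k/5\rfloor}\leq C2^{-k}.
\]
Call a path \textbf{$k$-thin} if it has a subarc of diameter at least $r_k$ and capacity less than $c_6u_k$. Given that $K_n$ is $k$-thin, fix such a subarc. By Step 2, with conditional probability at least $1/2$, every $\ell_j$ on it has diameter less than $\kappa s_k$. The corresponding stretch of $X$ contains at least $\Delta k/5$ complete trials, and then they all fail. Therefore
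\[
\bP_0(K_n\text{ is $k$-thin})\leq2\,\bP_0(\mathcal F_k).
\]
Apply the same argument to the measure on finite walks in $D$ that carries the extra weight $e^{-t/n^2}$ for length $t$. This weight only thins the soup, so
\[
\sum_te^{-t/n^2}\,\bP_0(t<T,\ \eta_t\text{ is $k$-thin})\leq Cn^2\,\bP_0(\mathcal F_k).
\]

\emph{Step 4: Wiener's test.} Suppose that a path is not $k$-thin for any $k\in[k_0,k_1]$, where $2^{-k_0}\leq\delta/100$. Let $y$ be within $2^{-k_1}n$ of a subarc of diameter at least $\delta n$. For each such $k$, the subarc has a piece crossing from distance $2r_k$ to distance $3r_k$ from $y$, and this piece has capacity at least $c_6u_k$. By (G), a walk from distance $r_k$ hits this piece before reaching distance $100r_k$ with probability at least $c_7/k$. Using the $k$ divisible by $10$, the walk from $y$ misses the subarc with probability at most $\prod(1-c_7/k)$. For any $k_0$, this is less than $\delta$ once $k_1$ is large. Since the bounds of Step 3 are summable in $k$ and $T/n^2$ is tight, the lemma follows.
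\end{proof}

\begin{lemma}\label{lem:simple}
The curves $n^{-1}K_n$ are tight. Every subsequential limit is a simple curve that meets the unit sphere only at its end.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:simple}]
The walk visits the vertices of $K_n$ in order, so $K_n$ makes no more oscillations of any given size than $X$ does. This gives tightness. Any limit lies in the range of the limiting Brownian motion, which gives the last assertion.

For simplicity of the limit, fix $\delta>0$. We must show that, as $n\to\infty$ and then $\eps\to0$, it is unlikely that some subarc $K_n[j,j']$ has diameter at least $\delta n$ and endpoints within $\eps n$ of each other. For any path, let $j_0=0$, and let $j_{i+1}$ be the first index after $j_i$ at which it is at distance at least $\delta n/10$ from its position at $j_i$. \textbf{Mark} the times in an arithmetic progression with spacing $\lfloor\gamma n^2\rfloor$ and an independent uniform offset.

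Choose $\gamma$, then $\delta'<\delta/10$, and then $\eps$ small. By the invariance principle and Lemma~\ref{lem:hittable}, the following hold with high probability before time $T$.
\begin{enumerate}
\item Every time interval in which $X$ moves a distance $\delta n/10$ contains a mark.
\item After coming within $3\delta'n$ of $\partial D$, the walk does not move a distance $\delta n/20$.
\item At every mark $t$, the path $\eta_t$ is $(\eps,\delta')$-hittable.
\end{enumerate}
Suppose that these hold and that a subarc as above exists. Take $i$ minimal with $j_i>j$, so that $j_{i+2}<j'$. There is a mark $t$ between the times at which $K_n(j_{i+1})$ and $K_n(j_{i+2})$ are permanently added to the loop erasure. Then $\eta_t[0,j_i]=K_n[0,j_i]$, and this arc stays at distance at least $3\delta'n$ from $\partial D$. Between times $t$ and $T$, the walk comes within $\eps n$ of this arc but never hits it.

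For each pair $(t,i)$, this has probability at most $\delta'$, by hittability and the strong Markov property. The number of pairs is tight, with a bound that does not depend on $\delta'$ or $\eps$. The claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:scaling}}

\begin{proof}[Proof of Proposition~\ref{prop:ball}]
Let $K$ be a subsequential limit, coupled so that $n^{-1}K_n\to K$ almost surely. Let $U$ be the closed $r$-neighbourhood of a finite set, contained in the open unit ball and avoiding $0$. For all but countably many $r$, the curve $K$ almost surely either avoids $U$ or meets its interior. We take such an $r$, and put $U_n=nU\cap\Z^3$. By the loop soup description of the erased loops,
\begin{equation}\label{eq:recovery}
\bP_0(X[0,T]\cap U_n=\emptyset)=\mathbf E_0\big[\mathbf 1(K_n\cap U_n=\emptyset)\,e^{-\lambda_D(U_n,K_n)}\big],
\end{equation}
where $\lambda_D$ is the loop measure of the walk killed on leaving $D$.

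On the event $K\cap U=\emptyset$, we claim that $\lambda_D(U_n,K_n)$ converges in probability to the Brownian loop measure of the loops in the ball that meet both $U$ and $K$. Use \eqref{eq:trace} with $E=U_n$. Cut $U$ by a generic fine grid into small cells $U^i$, with lattice versions $U_n^i$, and choose $y_n^i\in U_n^i$ with $y_n^i/n$ convergent. The function $Q^j(\cdot,z)$ extends to a nonnegative harmonic function on $D\setminus K_n$. So (H) shows that $\tr Q^j$ equals
\[
\sum_iQ^j(y_n^i,U_n^i)
\]
up to a factor that tends to $1$, uniformly in $j$, as $n\to\infty$ and then the mesh tends to $0$.

Each term of this sum converges to its Brownian counterpart. Indeed, (I) lets us follow the walk until it comes within $\eps n$ of $K_n$, and Lemma~\ref{lem:hittable} shows that it then hits $K_n$ nearby. The terms also decay exponentially in $j$, uniformly in $n$, since each round trip has macroscopic size and the walk is killed on $\partial D$. Decomposing a Brownian loop at its alternating visits to $U$ and $K$ gives the same series \eqref{eq:trace} for the Brownian hitting kernel. This proves the claim.

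Letting $n\to\infty$ in \eqref{eq:recovery}, the Brownian range and the closed union of $K$ with its loops avoid $U$ with the same probability. Both sets are the closures of their intersections with the open ball, so these probabilities determine their laws. Lemma~\ref{lem:simple} and Theorem~\ref{thm:cls} now identify the law of the range of $K$. A simple curve from $0$ is determined by its range. The limit thus does not depend on the subsequence or the environment, and the same argument applies to unit conductances.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
By \eqref{eq:subtree}, $\Gamma$ has the law of the loop erasure of $X[0,\infty)$, with the environment biased by $\psi_0/\theta$. It therefore suffices to show that the quenched law of this rescaled loop erasure converges in probability to the stated limit.

Theorem~\ref{thm:ads} and optional stopping for $g(\cdot,0)$ show that, for fixed $r<r'$,
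\begin{equation}\label{eq:noreturn}
\limsup_n\bP_0\big(X\text{ returns to }B(0,rn)\text{ after leaving }B(0,r'n)\big)\leq(r/r')^{d-2}.
\end{equation}
Hence the entire curve $n^{-1}X$ converges in the sphere to a Brownian path. If $d\geq4$, this path is almost surely simple. The largest spherical diameter of an erased loop then tends to $0$, and the loop erasure has the same limit.

If $d=3$, then \eqref{eq:noreturn} shows that the loop erasure of $X[0,\infty)$ and that of $X$ stopped on leaving $B(0,rn)$ are close in the sphere after rescaling, with probability tending to $1$ as $n\to\infty$ and then $r\to\infty$. The same holds for unit conductances. The theorem follows by applying Proposition~\ref{prop:ball} at radius $rn$.
\end{proof}

\end{document}
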